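\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{convention}[thm]{Convention}
\numberwithin{equation}{section}
\newcommand{\Geo}{\textsc{Geodesic}}
\newcommand{\Cha}{\textsc{Chart}}

\title[Word and conjugacy problems in free Burnside groups]{Time complexity of the word and conjugacy problems in free Burnside groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20F10, 20F50, 20F06, 20F65, 68Q25}
\keywords{Free Burnside groups, word problem, conjugacy problem, time complexity}

\begin{document}

\begin{abstract}
Novikov and Adian proved that the word and conjugacy problems are solvable in the free Burnside group $B(m,n)$ of large odd exponent $n$. We show that, for every sufficiently large odd $n$, both problems can be solved in deterministic polynomial time. Geodesic words, conjugating elements and centralizers can also be computed in polynomial time. The proof adapts cyclic curve shortening, as used by Bumagin for relatively hyperbolic groups, to groups whose defining relators occur at all scales.
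\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The free Burnside group $B(m,n)$ is the quotient of the free group of rank $m\geq 2$ by the subgroup generated by all $n$-th powers. For fixed $m$ and $n$, Dehn's decision problems take the following form.

\textbf{The Word Problem.} Given a word in the generators, decide whether it represents the identity of $B(m,n)$.

\textbf{The Conjugacy Problem.} Given two words in the generators, decide whether they represent conjugate elements of $B(m,n)$.

We also consider the constructive version of the second problem.

\textbf{The Conjugacy Search Problem.} Given two words that represent conjugate elements of $B(m,n)$, find a conjugating element.

For large odd $n$ the group $B(m,n)$ is infinite and not finitely presented. Novikov and Adian solved the word and conjugacy problems for these groups in 1968~\cite{NA1,NA2}, and Adian extended the solutions to all odd $n\geq665$~\cite{Adian}. Ol'shanskii gave a geometric treatment~\cite{Ol}, and Ivanov~\cite{Ivanov} and Lysenok~\cite{Lys96} developed the theory for large even exponents.

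Much less is known about complexity. Storozhev's polynomial isoperimetric inequality relative to the law $x^n=1$ (see~\cite{BORS}) puts the word problem in NP, and so gives an exponential time algorithm. Coulon~\cite{Coulon} characterized the trivial words by elementary moves on high powers, but these moves need not shorten a word. Further approaches to $B(m,n)$ are due to Lysenok~\cite{Lys23} and to Atkarskaya, Rips and Tent~\cite{ART}. Darbinyan~\cite{Darbinyan} obtained fast algorithms for certain limits of hyperbolic groups, using relators of very sparse lengths. To our knowledge, no polynomial time algorithm has been given for either problem in an infinite free Burnside group. We prove the following two theorems.

\begin{thm}\label{thm:word}
There is $n_0$ such that the following holds for all odd $n\geq n_0$ and all $m\geq2$. There is a deterministic polynomial time algorithm that, given a word $w$, computes the shortlex least word equal to $w$ in $B(m,n)$. In particular, the word problem in $B(m,n)$ is solvable in polynomial time.
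\end{thm}

\begin{thm}\label{thm:conj}
For $m$ and $n$ as in Theorem~\ref{thm:word}, each of the following can be done in deterministic polynomial time in $B(m,n)$.
\begin{enumerate}
\item Decide whether two elements are conjugate, and find a conjugating element if they are.
\item Find a generator of the centralizer of a nontrivial element.
\item Decide whether two finite tuples are simultaneously conjugate, and find a conjugating element if they are.
\end{enumerate}
\end{thm}

The group is fixed in these statements. We do not estimate $n_0$, the degrees of our polynomials are large and depend on $n$, and we do not treat even exponents.

Our model is Bumagin's solution to the conjugacy problem in relatively hyperbolic groups~\cite{Bumagin}, which builds on Farb's curve shortening~\cite{Farb} and on the algorithm of Bridson and Haefliger for hyperbolic groups~\cite{BH}. One first shortens the input words cyclically. Cyclic permutations of two long shortened words, if conjugate at all, are then conjugate by an element of a fixed finite list. Excursions into parabolic cosets are passed to a subroutine.

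In $B(m,n)$ the part of the parabolic cosets is played by the loops labelled by the relators. These have all sizes, and the label of a large loop may travel halfway around many smaller ones. So the subroutine has to be the algorithm itself, run at a smaller scale. Also, no fixed list of conjugators is available. The known bound on the length of a conjugator between cyclic permutations is linear, which leaves exponentially many candidates. We replace the list by a labelled graph of polynomial size, which we call a \emph{chart}. It is built from a geodesic $p$, and contains the middle part of every geodesic whose ends are near those of $p$. As a by-product we obtain a geometric statement.

\begin{thm}\label{thm:interval}
For $m$ and $n$ as in Theorem~\ref{thm:word}, the union of all geodesics from $1$ to $g$ in the Cayley graph of $B(m,n)$ has size polynomial in the length of $g$. It can be computed in polynomial time from any word representing $g$.
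\end{thm}

A recursion making polynomially many calls at each scale would only give time $L^{O(\log L)}$ on inputs of length $L$. Two facts allow us to make a bounded number of calls. First, a large loop that runs along $p$ is coarsely determined by the two places where it leaves $p$. So it is enough to keep one high power for each of boundedly many pairs of places. Second, a nontrivial element cannot almost fix two distant points. So smaller charts can be glued exactly, using only the approximate positions of their vertices.

The facts about diagrams that we need are due to Ol'shanskii and are collected in Theorem~\ref{thm:Ol}. Lemma~\ref{lem:ladder} is a variant of the ladder lemmas of small cancellation theory, cf.~\cite{Strebel,Lys23}. Computing with labelled graphs that map to a Cayley graph is an old idea, familiar from coset enumeration and from~\cite{Stallings}.

Section~\ref{sec:def} fixes the terminology and the constants. The geometric estimates are proved in Section~\ref{sec:est}. Section~\ref{sec:prelim} describes the precomputed data and a graph search, and Section~\ref{sec:alg} contains the algorithms.

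\section{Definitions and Notation}\label{sec:def}

Let $B=B(m,n)$. Let $X$ be the Cayley graph of $B$ with respect to the free generators, and let $d$ be its metric. We identify the vertices of $X$ with the elements of $B$, which acts on the left. The metric of any other graph or diagram $Y$ is written $d_Y$. A word $w$ has $|w|$ letters, and $w$ also denotes the element it represents and the path from $1$ that it labels. A path $q$ has length $|q|$, ends $q_-$ and $q_+$, and subpaths $q[x,y]$.

\begin{Def}
A path $q$ in $Y$ is \emph{$\lambda$-taut} if $|q'|\leq\lambda\, d_Y(q'_-,q'_+)$ for every subpath $q'$ of $q$. A set of vertices is \emph{$r$-separated} if its pairwise distances exceed $r$.
\end{Def}

\begin{Def}
A \emph{chart} is a finite connected graph $\Gamma$, with directed edges labelled by generators, together with a label-preserving map $\Gamma\to X$. The map need not be injective. A \emph{lift} of a path $q$ in $X$ is a path in $\Gamma$ that is mapped to $q$. For vertices $v,v'$ of $\Gamma$ we write $d(v,v')$ for the distance between their images, so that $d\leq d_\Gamma$.
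\end{Def}

An algorithm stores a chart as a labelled graph with a base vertex. The map to $X$ is determined by the image of that vertex. Identifying vertices with the same image turns a chart into a chart.

\subsection{Free Burnside groups}
In \cite[\S\S18--19]{Ol}, for large odd $n$, the group $B$ is presented by relators $A^n$, where $A$ runs over a set of words called \emph{periods}.

\begin{Def}
A \emph{loop} is a closed path in $X$ labelled by $A^n$ for a period $A$. A path is \emph{straight} if it is a geodesic, or an arc of a loop $R$ of length at most $|R|/2$.
\end{Def}

We use van Kampen diagrams over this presentation, with the conventions of \cite[Chapters 4--6]{Ol}. Diagrams may contain auxiliary $0$-cells and edges of length zero. These can be inserted, without changing distances, to make the contours of diagrams and subdiagrams simple. By a \emph{cell} we always mean one labelled by a relator. A disc diagram without cells collapses to a tree. A disc diagram bounded by a closed path of $X$ maps to $X$. This map does not increase distances, and it sends contours of cells to loops.

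A \emph{section} of a contour is a subpath of it. A \emph{contiguity subdiagram} of a cell $\pi$ to a section $q$ is a disc subdiagram of a special kind, not containing $\pi$; see \cite[\S14]{Ol}. Its contour consists of an \emph{inner arc} on $\partial\pi$, an \emph{outer arc} on $q$, and two \emph{side arcs} joining their ends. Its \emph{degree} is the length of the inner arc divided by $|\partial\pi|$. We use only the following properties.

\begin{thm}[Ol'shanskii \cite{Ol}]\label{thm:Ol}
For every $\tau>0$ the following statements hold for all sufficiently large odd $n$ and all $m\geq 2$.
\begin{enumerate}
\item Every element of $B$ is conjugate to a power of a period, and every period has order $n$. The centralizer of a nontrivial element is cyclic.
\item Every closed path in $X$ bounds a reduced disc diagram. If $\pi$ is a cell of a reduced disc diagram $\Delta$, then $(1-\tau)|\partial\pi|\leq|\partial\Delta|$.
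\item In a reduced disc diagram, the side arcs of a contiguity subdiagram of $\pi$ are shorter than $\tau|\partial\pi|$. Its inner arc $e'$ and outer arc $e$ satisfy $(1-\tau)|e'|\leq|e|+2\tau|\partial\pi|$.
\item Suppose that a reduced disc diagram has a cell and that its contour is divided into four sections. Then some cell has disjoint contiguity subdiagrams to these sections, at most one to each, whose degrees add up to more than $1-\tau$.
\item Let $R$ be a loop with period $A$, and let $t$ be a path in $X$ with both ends on $R$. Then there are a path $p$ running along $R$, with the same ends as $t$, and a reduced disc diagram $\Delta$ bounded by $pt^{-1}$, with the following properties. The section $p$ is $(1-\tau)^{-1}$-taut in $\Delta$. In any disc subdiagram of $\Delta$, a contiguity subdiagram of degree at least $\tau$ to a subpath of $p$ has outer arc shorter than $2|A|$.
\item If the words $u$ and $v$ represent nontrivial conjugate elements, then $u'=zv'z^{-1}$ in $B$ for some cyclic permutations $u',v'$ of $u,v$ and some word $z$ with $|z|<\tau(|u|+|v|)$.
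\end{enumerate}
\end{thm}

Here are the sources in~\cite{Ol}. Reduced diagrams are A-maps by Lemma~19.4, and we take the auxiliary parameters $\beta,\gamma,\varepsilon,\zeta$ of that book smaller than $\tau$. Statement (1) is contained in Lemma~18.1 and Theorems~19.4 and~19.5. Statement (2) is Theorem~13.1 and Corollary~17.1. Statement (3) is Lemma~15.3 together with Lemma~15.1 and Theorem~17.1. Statement (4) is Corollary~16.1. For (5), one removes the cells that are $A$-compatible with $p$, as in \S13. Then $p$ is a smooth section of rank $|A|$ by Lemma~19.5, and the two properties are Theorem~17.1 and the definition of smoothness in \S15. Statement (6) is Lemma~17.1, applied to a reduced annular diagram.

\subsection{Notation}\label{sec:constants}
Put $\theta=10^{-3}$ and $\rho=10^{-7}$. We choose, in this order:
\begin{itemize}
\item a sufficiently small $\sigma>0$;
\item a number $\tau>0$, sufficiently small in terms of $\sigma$;
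\item an odd $n\geq1/\tau$ for which Theorem~\ref{thm:Ol} holds;
\item an integer $\ell_0$, sufficiently large in terms of $\sigma$, $\tau$ and $n$.
\end{itemize}
The constants implied by $O(\cdot)$ are absolute: they depend on none of these choices. A quantity is \emph{bounded} if it has an upper bound that may depend on these choices and on $m$, but not on the input.

For a geodesic of length $\ell>\ell_0$ we use the two scales
\[
\mu=\lceil\theta\ell\rceil,\qquad s=\lceil\sigma\ell\rceil .
\]
We take $\sigma$ and $\tau$ so small that each of the finitely many quantities written $O(s)$ below is less than $\rho\mu/2$, and each one written $O(\tau\ell)$ is less than $\rho s/2$.

\section{Estimates}\label{sec:est}

\subsection{Loops and rotations}

\begin{lem}\label{lem:loop}
If $x$ and $y$ lie on a loop $R$, then $d(x,y)\geq(1-\tau)d_R(x,y)$. Hence straight paths are $1.01$-taut, and arcs of $R$ of length at most $0.6|R|$ are $2$-taut.
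\end{lem}
\begin{proof}
Apply Theorem~\ref{thm:Ol}(5) to a geodesic $t$ from $x$ to $y$. We get $|t|\geq(1-\tau)|p|\geq(1-\tau)d_R(x,y)$. If an arc has length $a\leq0.6|R|$, then its ends are at least $2a/3$ apart in $R$, which gives the last assertion.
\end{proof}

\begin{lem}\label{lem:axis}
Let the word $u$ be conjugate to $A^j$, where $A$ is a period and $0<|j|\leq n/2$. Let $v\in B$. Then $|j|\,|A|\leq1.1|u|$. Moreover, there is $h\in B$ such that $vuv^{-1}=hA^jh^{-1}$ and the loop labelled by $A^n$ starting at $h$ passes within $2|u|$ of $v$.
\end{lem}
\begin{proof}
By Theorem~\ref{thm:Ol}(6), we can write $u$ as $u_1u_2$ so that $u_2u_1=zWz^{-1}$ in $B$. Here $W$ is a cyclic permutation of $A^j$ and $|z|<\tau(|u|+|W|)$. Lemma~\ref{lem:loop} gives $(1-\tau)|W|\leq|u|+2|z|$. Therefore $|W|\leq1.1|u|$ and $|z|\leq3\tau|u|$. The required loop is the one containing the path labelled by $W$ that starts at $vu_1z$.
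\end{proof}

\begin{cor}\label{cor:rigid}
If $g\neq1$ moves each of two vertices $x,y$ by at most $r$, then $d(x,y)\leq nr$.
\end{cor}
\begin{proof}
Let $g$ be conjugate to $A^j$ with $0<|j|\leq n/2$. Apply Lemma~\ref{lem:axis} to geodesic words for $x^{-1}gx$ and $y^{-1}gy$. We obtain $g=hA^jh^{-1}=h'A^jh'^{-1}$, where the loops starting at $h$ and $h'$ pass within $2r$ of $x$ and $y$, respectively. The centralizer of $A^j$ is cyclic, has exponent dividing $n$ and contains $A$, so it equals $\langle A\rangle$. Thus $h^{-1}h'\in\langle A\rangle$, and the two loops coincide. Their length is at most $1.1nr$, so $d(x,y)\leq4r+0.55nr\leq nr$.
\end{proof}

Our algorithms do not know which words are periods. The next lemma allows them to use other words instead.

\begin{lem}\label{lem:cycle}
Let $c$ be a cycle labelled by $u^n$, mapped to $X$. Suppose that two vertices of $c$ are at distance $D>0$ in $X$, and that $n|u|\leq3.1D$. Then there is a loop $R$ with $|R|\leq4D$ at Hausdorff distance $O(|u|)$ from the image of $c$. Moreover,
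\[
d_c(x,y)\leq3\,d(x,y)+O(|u|)\qquad\text{for all vertices }x,y\text{ of }c.
\]
\end{lem}
\begin{proof}
Let $c$ start at $v$, and put $g=vuv^{-1}$. Since $D>2|u|$, we have $g\neq1$. By Lemma~\ref{lem:axis}, $g$ rotates a loop $R$ with period $A$ through $j$ periods, where $0<|j|\,|A|\leq1.1|u|$. Some vertex $v'$ of $R$ is within $2|u|$ of $v$. Then $d(g^iv,g^iv')\leq2|u|$ for all $i$, so $c$ lies within $3|u|$ of $R$. It follows that $|R|\geq2(D-6|u|)\geq1.9D$. On the other hand, $|j|\,|R|\leq1.1n|u|\leq3.41D$. Hence $|j|=1$ and $|R|\leq4D$.

So the points $g^iv'$ go once around $R$ in steps of length $|A|\leq1.1|u|$. This bounds the Hausdorff distance. Also $|u|\leq3.1D/n\leq2|A|$, so by Lemma~\ref{lem:loop},
\[
d_c(g^iv,g^kv)\leq2\,d_R(g^iv',g^kv')\leq3\,d(g^iv,g^kv)+12|u|.
\]
Every vertex of $c$ is within $|u|$ of some $g^iv$ along $c$, and the inequality follows.
\end{proof}

\subsection{Quadrilaterals}
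Consider a contiguity subdiagram of degree $\psi$, of a cell with perimeter $P$, to a $\lambda$-taut section. The ends of its outer arc $e$ are joined by the side arcs and the complement of the inner arc. So Theorem~\ref{thm:Ol}(3) gives
\begin{equation}\label{eq:degree}
\bigl((1-\tau)\psi-2\tau\bigr)P\leq|e|\leq\lambda(1-\psi+2\tau)P.
\end{equation}
In particular, $\psi<0.7$ if $\lambda=2$, and $\psi<0.51$ if $\lambda=1.01$.

The following lemma says that when two taut sections stay apart for a long time, a single cell is responsible.

\begin{lem}\label{lem:ladder}
Let $p$ and $q$ be nonoverlapping $2$-taut sections of the contour of a reduced disc diagram $\Delta$. Put $\phi(z)=d_\Delta(z,p)$. Let $J$ be a subpath of $q$ on which $\phi\geq\eta$, where $\eta\geq10\tau|\partial\Delta|$ and $\eta>0$. Put $r_\pm=\phi(J_\pm)$ and $r=\max\{r_-,r_+\}$, and assume that $|J|\geq100r$.

Then, in a disc subdiagram of $\Delta$, some cell $\pi$ has disjoint contiguity subdiagrams to subpaths of $p$ and $J$ such that:
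\begin{enumerate}
\item the outer arc on $J$ omits at most $8r_-$ edges at the start of $J$, and at most $8r_+$ at the end;
\item the two gaps between the inner arcs on $\partial\pi$ have length at most $2r$ each;
\item $|\partial\pi|\geq0.8|J|$.
\end{enumerate}
In particular, the two degrees add up to at least $0.95$.
\end{lem}
\begin{proof}
Choose $b_1\in J$ minimizing $\phi(b)+\frac14|q[J_-,b]|$. Then $\phi(b_1)\leq r_-$ and $|q[J_-,b_1]|\leq4r_-$, and
\begin{equation}\label{eq:min}
\phi(y)\geq\phi(b_1)-\tfrac14|q[b_1,y]|\qquad\text{for all }y\in J\text{ after }b_1.
\end{equation}
Choose $b_2$ symmetrically, and put $q'=q[b_1,b_2]$. Then $|q'|\geq92r$ and $d_\Delta(b_1,b_2)\geq46r$.

Let $t_i$ be a shortest path in $\Delta$ from $b_i$ to $p$. The paths $t_1$ and $t_2$ are disjoint. Neither returns to $q'$ after leaving $b_i$, by \eqref{eq:min} and the tautness of $q$. So $t_1$, $q'$, $t_2$ and a subpath $p'$ of $p$ bound a disc subdiagram $\Delta'$. All four sections are $2$-taut.

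The diagram $\Delta'$ has a cell. Otherwise it collapses to a tree in which $q'$ is a geodesic, and the middle vertex of $q'$ lies on one of the other three sections. But this vertex is more than $r$ away from $b_1$ and $b_2$, and at least $\eta$ away from $p$.

Let $\pi$ be the cell given by Theorem~\ref{thm:Ol}(4) for $\Delta'$, and put $P=|\partial\pi|$. Denote its contiguity subdiagrams to $p',q',t_1,t_2$ by $\Gamma_p,\Gamma_q,\Gamma_1,\Gamma_2$; some of them may be absent. By Theorem~\ref{thm:Ol}(2), $\tau P\leq\eta/5$. Those that are present occur in the same cyclic order around $\partial\pi$ and around $\partial\Delta'$. The facing ends of two consecutive outer arcs are joined by two side arcs and a gap on $\partial\pi$. Hence their distance is less than $3\tau P<\eta$.

Suppose that $\Gamma_p$ or $\Gamma_q$ is absent. Then $\Gamma_1$ and $\Gamma_2$ are not both present, since they would be consecutive and we would have $d_\Delta(b_1,b_2)\leq3r$. As every degree is less than $0.7$, exactly two subdiagrams are present. By symmetry we may assume that they are $\Gamma_1$ and one of $\Gamma_p,\Gamma_q$. By \eqref{eq:degree}, both outer arcs are longer than $P/4$. Let $c\in t_1$ and $y$ be their ends remote from the common corner of the two sections, so that $d_\Delta(c,y)<3\tau P$. If $y\in p'$, this contradicts $\phi(c)\geq P/4$. If $y\in q'$, put $D=|q[b_1,y]|\geq P/4$. Then
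\[
\phi(y)\leq\phi(b_1)-d_\Delta(b_1,c)+3\tau P\leq\phi(b_1)-D/2+6\tau P<\phi(b_1)-D/4,
\]
which contradicts \eqref{eq:min}.

So $\Gamma_p$ and $\Gamma_q$ are present. They are not consecutive on either side, because $\phi\geq\eta$ on $q'$. Hence $\Gamma_1$ and $\Gamma_2$ are present as well. The start of the outer arc of $\Gamma_q$ is within $\eta$ of $t_1$, so it is within $2r_-$ of $b_1$. Along $q$, it is within $4r_-$ of $b_1$ and within $8r_-$ of $J_-$. The other end is symmetric, and (1) follows.

By Theorem~\ref{thm:Ol}(3), the gap that contains the inner arc of $\Gamma_i$ has length at most $\tau P+(r+2\tau P)/(1-\tau)\leq2r$. This is (2). Finally, the outer arc of $\Gamma_q$ has length at least $0.84|J|$, and its ends are at most $(\frac12+2\tau)P$ apart. Tautness gives (3). The two gaps together have length at most $4r\leq0.05P$.
\end{proof}

\begin{lem}\label{lem:convex}
A $2$-taut path $q$ in $X$ whose ends are within $r$ of a loop $R$ stays within $O(r+\tau|R|)$ of $R$.
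\end{lem}
\begin{proof}
We have $|q|\leq4r+|R|$. Extend $q$ by geodesics to a path $t$ with ends on $R$, and take $p$ and $\Delta$ from Theorem~\ref{thm:Ol}(5). Then $|\partial\Delta|=O(r+|R|)$. Put
\[
\eta=\bigl\lceil r+\tau|R|+10\tau|\partial\Delta|\bigr\rceil .
\]
Since $\tau|R|\geq1$, we have $\eta=O(r+\tau|R|)$.

Suppose that $d_\Delta(z,p)>100\eta$ for some $z\in q$. Let $J$ be the maximal subpath of $q$ containing $z$ on which the distance to $p$ is at least $\eta$. This distance equals $\eta$ at both ends of $J$, and $|J|\geq100\eta$. Lemma~\ref{lem:ladder} gives a cell of perimeter at least $80\eta$, whose degree to $p$ is at least $0.95-0.7=0.25$. By \eqref{eq:degree}, the outer arc on $p$ is longer than $2\eta\geq2|R|/n$. This contradicts Theorem~\ref{thm:Ol}(5).
\end{proof}

\begin{prop}\label{prop:structure}
Let $p$ be a geodesic of length $\ell>\ell_0$. Let $q$ be a straight path whose ends are within $2\rho\ell$ of the corresponding ends of $p$. Then there are pairwise disjoint subpaths $I_j$ of $q$, loops $R_j$ and subpaths $p[a_j,b_j]$ with the following properties.
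\begin{enumerate}
\item A vertex of $q$ that lies in no $I_j$, and is at least $\mu$ away from both ends along $q$, is within $10^5s$ of $p$.
\item Both $I_j$ and $p[a_j,b_j]$ lie within $O(\tau\ell)$ of $R_j$.
\item Each end of $I_j$ is within $5\rho\ell$ of $a_j$ or $b_j$.
\item $d(a_j,b_j)\geq0.43|R_j|\geq3\cdot10^4s$, and $|R_j|\leq3\ell$.
\end{enumerate}
\end{prop}
\begin{proof}
Join the corresponding ends of $p$ and $q$ by geodesics, and fill the quadrilateral with a reduced diagram $\Delta$. Then $|\partial\Delta|\leq2.1\ell$, so $s\geq10\tau|\partial\Delta|$ and every cell has perimeter at most $3\ell$. Put $\phi(z)=d_\Delta(z,p)$. Call $z\in q$ \emph{high} if $\phi(z)>10^5s$ and $z$ is at least $\mu$ away from both ends along $q$.

Consider the maximal subpaths $J$ of $q$ on which $\phi\geq s$ and which contain a high vertex. Let $b$ be an end of such a $J$, and let $z\in J$ be high. Either $\phi(b)=s$, or $b$ is an end of $q$ and $\phi(b)\leq2\rho\ell$. In both cases,
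\[
|q[b,z]|\geq\max\{100\phi(b),\ (10^5-1)s\}.
\]
So Lemma~\ref{lem:ladder} applies to $J$ with $\eta=s$. Let $R_j$ be the image of the contour of the resulting cell, and let $I_j$ and $p[a_j,b_j]$ be the two outer arcs.

By Lemma~\ref{lem:ladder}(1), $I_j$ contains all high vertices of $J$. This proves (1). The side arcs are shorter than $\tau|R_j|$. So Lemma~\ref{lem:convex} gives (2), and Lemma~\ref{lem:ladder}(2) gives (3). The degree to $q$ is less than $0.51$, so the degree to $p$ is more than $0.44$. Now (4) follows from \eqref{eq:degree} and Lemma~\ref{lem:ladder}(3).
\end{proof}

\section{Preliminary computations}\label{sec:prelim}

\subsection{Short words}
We store the ball of radius $3\ell_0$ in $X$ as a labelled graph. It does not depend on the input, and it can be computed because the word problem is solvable. Apart from this ball, the algorithms use only the law $x^n=1$. Periods and diagrams occur only in the proofs.

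\subsection{Searching a labelled graph}

\begin{lem}\label{lem:search}
Fix $k$. Given vertices $v_1,\dots,v_k,v_1',\dots,v_k'$ of a finite labelled graph, one can decide in polynomial time whether a single word labels a path from $v_i$ to $v_i'$ for every $i$. If so, one can find a shortest such word.
\end{lem}
\begin{proof}
Use breadth-first search in the graph whose vertices are $k$-tuples of vertices, and in which an edge moves all coordinates along edges with the same label.
\end{proof}

By trying all tuples $(v_0,\dots,v_k)$, we can therefore find in polynomial time a shortest word $u$, if there is one, such that $u^k$ labels a path between two prescribed vertices.

\section{Algorithms}\label{sec:alg}

\begin{convention}\label{conv}
We define two mutually recursive procedures.

The procedure $\Geo$ takes a word $w$ and returns a geodesic word equal to $w$ in $B$. The \emph{size} of its input is $|w|$.

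The procedure $\Cha$ takes a geodesic word $p$ of length $\ell$ and a word $t$ with $|t|\leq\rho\ell$. The \emph{size} of its input is $\ell$. It returns a chart $\Gamma(p,t)$ with marked vertices $x$ and $y$, mapped to $1$ and $pt$, with the following properties.
\begin{enumerate}
\item[(C1)] The graph $\Gamma(p,t)$ has diameter at most $10\ell$.
\item[(C2)] Let $q$ be a straight path with $d(q_-,1)\leq\rho\ell$ and $d(q_+,pt)\leq\rho\ell$. Delete the first $\lfloor\ell/10\rfloor$ edges of $q$ unless $q_-=1$, and the last $\lfloor\ell/10\rfloor$ edges unless $q_+=pt$. The remaining path, called the \emph{core} of $q$, has a lift to $\Gamma(p,t)$. This lift starts at $x$ if $q_-=1$, and ends at $y$ if $q_+=pt$.
\end{enumerate}
We write $\Gamma(p)$ when $t$ is empty.

Inputs of size at most $\ell_0$ are handled with the stored ball. For these, $\Gamma(p,t)$ is the ball of radius $\lfloor3\ell\rfloor$ in $X$. On a larger input of size $L$, $\Cha$ calls both procedures at sizes at most $L/2$. The procedure $\Geo$ calls $\Cha$ at sizes at most $L$, and itself at sizes at most $L/2$. So in proving correctness we may assume, by induction, that all calls return correct answers.
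\end{convention}

\subsection{Gluing charts}\label{sec:glue}
Let $Y$ be a chart, possibly with two marked vertices, and let $\kappa\geq1000n/\rho$ be an integer. The \emph{thickening} $Y^+$ of $Y$ at scale $\kappa$ is built in two steps.

\emph{Step 1.} Let $N$ consist of a maximal $(\rho\kappa/2)$-separated set in $Y$ and the marked vertices. For each ordered pair $a,b\in N$ with $d_Y(a,b)\leq51\kappa$, apply $\Geo$ to the label of a shortest path from $a$ to $b$ in $Y$. Let $p_{ab}$ be the result. If $\kappa\leq|p_{ab}|\leq5\kappa$, attach a copy of $\Gamma(p_{ab})$ to $Y$ by identifying its marked vertices with $a$ and $b$. This produces a chart $Z$.

\emph{Step 2.} Put $h=\lfloor\kappa/(1000n)\rfloor$. Choose a maximal $h$-separated set in $Z$. For each vertex $v$, choose a member $\bar v$ of this set with $d_Z(v,\bar v)\leq h$. For every two members at distance at most $130\kappa$ in $Z$, compute their distance in $X$ by one call of $\Geo$.

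Suppose that $d_Z(\bar v,\bar v')\leq130\kappa$. We call $v$ and $v'$ \emph{near} if $d(\bar v,\bar v')\leq2h$, and \emph{far} if $d(\bar v,\bar v')\geq\kappa/10$. Identify $v$ with $v'$ whenever one word labels paths in $Z$ from $v$ to $e$ and from $v'$ to $e'$, where
\[
v,v'\text{ are near},\qquad e,e'\text{ are near},\qquad v,e\text{ are far}.
\]
This condition is tested by Lemma~\ref{lem:search}. The quotient graph is $Y^+$.

\begin{lem}\label{lem:thick}
The graph $Y^+$ is a chart, and each of its vertices is within $50\kappa$ of the image of $Y$.

Let $q$ be a path in $X$ whose subpaths of length at most $4\kappa$ are straight. Let $q$ be divided by vertices $z_0=q_-,z_1,\dots,z_k=q_+$, with $k\geq2$, into pieces of lengths between $\kappa$ and $2\kappa$. Suppose that there are vertices $y_0,\dots,y_k$ of $Y$ with
\[
d(z_i,y_i)\leq\rho\kappa/2,\qquad d_Y(y_i,y_{i+1})\leq25\kappa .
\]
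Then, after at most $\kappa/2$ edges are deleted at each end, $q$ has a lift to $Y^+$. The ends of the lift are within $50\kappa$ of $y_0$ and $y_k$ in $Y^+$. If $y_0$ is a marked vertex mapped to $z_0$, then nothing is deleted at the start and the lift starts at $y_0$. The same holds for $y_k$.
\end{lem}
\begin{proof}
Suppose that $v$ and $v'$ are identified in Step 2. Let $g\in B$ take the image of $v$ to that of $v'$. Since the two paths have the same label, $g$ also takes the image of $e$ to that of $e'$. So $g$ moves the images of $v$ and $e$ by at most $4h$. But $d(v,e)\geq\kappa/10-2h>4hn$, so $g=1$ by Corollary~\ref{cor:rigid}. Thus only vertices with equal images are identified, and $Y^+$ is a chart. The bound $50\kappa$ follows from (C1).

Replace each $y_i$ by a nearest vertex of $N$; marked vertices do not change. Now $d(z_i,y_i)\leq\rho\kappa$ and $d_Y(y_i,y_{i+1})\leq25.1\kappa$. The straight path $q_i=q[z_i,z_{i+2}]$ has length between $2\kappa$ and $4\kappa$. Hence $\kappa\leq d(y_i,y_{i+2})\leq4.1\kappa$, and Step 1 attaches a chart $\Gamma_i$ at $y_i$ and $y_{i+2}$. It has diameter at most $41\kappa$. By (C2), the core of $q_i$ lifts to $\Gamma_i$. This core omits at most $0.41\kappa$ edges at each end of $q_i$.

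The cores of $q_i$ and $q_{i+1}$ therefore share a subpath $f$ of $q[z_{i+1},z_{i+2}]$ with $|f|\geq0.17\kappa$. Let its lifts to $\Gamma_i$ and $\Gamma_{i+1}$ run from $v$ to $e$ and from $v'$ to $e'$. Any two of $\bar v,\bar e,\bar v',\bar e'$ are within $(41+26+41)\kappa+2h\leq130\kappa$ in $Z$. The vertices $v,v'$ have the same image, and so do $e,e'$. Hence both pairs are near. Also $d(\bar v,\bar e)\geq0.16\kappa-2h\geq\kappa/10$, so $v$ and $e$ are far. Thus $v$ and $v'$ are identified in $Y^+$.

We can now follow the lift in $\Gamma_i$ as far as $v$, and continue from $v'$ in $\Gamma_{i+1}$. Doing so for all $i$ gives the required lift. The assertions about its ends follow from (C1) and (C2) for $\Gamma_0$ and $\Gamma_{k-2}$.
\end{proof}

\subsection{The chart of a geodesic}\label{sec:chart}
Let $(p,t)$ be an input of size $\ell>\ell_0$, and let $s$ and $\mu$ be as in Section~\ref{sec:constants}. The procedure $\Cha$ works as follows.

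\emph{Step A.} Regard the path $p$ as a chart, and compute its thickening $p^+$ at scale $s$.

\emph{Step B.} Call a vertex of $p$ a \emph{grid vertex} if its distance from $1$ is a multiple of $s$. Consider each ordered pair $a,b$ of grid vertices with $d(a,b)\geq10^4s$. Look for a path in $p^+$ with label $u^k$, where
\[
1\leq k<n,\qquad n|u|\leq3\,d(a,b),
\]
whose ends are within $60s$ of $a$ and $b$, respectively, in $p^+$. If there are such paths, choose \emph{just one}.

\emph{Step C.} Start with a path labelled by $pt$, and mark its ends $x$ and $y$. For each choice made in Step B, add a cycle $c_{ab}$ labelled by $u^n$. Join $a$ to the initial vertex of this cycle, and $b$ to the vertex reached after reading $u^k$. For these two connections use new paths of length at most $60s$, with labels copied from $p^+$. Since $u^n=1$ in $B$, the result is a chart $Y$. Return its thickening at scale $\mu$ as $\Gamma(p,t)$.

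All calls made here have size at most $130\mu\leq\ell/2$.

\begin{prop}\label{prop:chart}
The chart $\Gamma(p,t)$ satisfies \textup{(C1)} and \textup{(C2)}.
\end{prop}
\begin{proof}
Each cycle has length at most $3\ell$, so $Y$ has diameter at most $5\ell$. Hence $\Gamma(p,t)$ has diameter at most $5\ell+100\mu\leq10\ell$, which is (C1).

Consider a cycle $c_{ab}$. Its two attaching vertices are at distance $D\geq d(a,b)-120s\geq0.98\,d(a,b)$ in $X$. So Lemma~\ref{lem:cycle} applies, with $|u|\leq3\ell/n\leq3\tau\ell$. Thus the image of $c_{ab}$ is at Hausdorff distance $O(\tau\ell)$ from a loop $R_{ab}$ of length $O(\ell)$, and
\begin{equation}\label{eq:cycle}
d_Y(v,v')\leq3\,d(v,v')+O(\tau\ell)\qquad\text{for }v,v'\in c_{ab}.
\end{equation}

Let $q$ be as in (C2), and apply Proposition~\ref{prop:structure} to $p$ and $q$. Fix $j$, and let $a$ and $b$ be grid vertices within $s$ of $a_j$ and $b_j$.

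\emph{Claim 1. Step B makes a choice for the pair $a,b$.}

Send each vertex of $p[a_j,b_j]$ to a nearest vertex of $R_j$. Let $a'$ and $b'$ be the images of $a_j$ and $b_j$. By Proposition~\ref{prop:structure}(2) and Lemma~\ref{lem:loop}, consecutive images are $O(\tau\ell)$ apart along $R_j$. So one of the two arcs of $R_j$ from $a'$ to $b'$, say $f$, lies within $O(\tau\ell)$ of $p$. By Proposition~\ref{prop:structure}(4), both arcs have length between $0.42|R_j|$ and $0.58|R_j|$.

Divide $f$ into pieces of lengths between $s$ and $2s$. To each division point assign a vertex of $p$ at distance $O(\tau\ell)$, using $a_j$ and $b_j$ for the two ends. Since $p$ is geodesic, consecutive assigned vertices are at most $3s$ apart along $p$. So Lemma~\ref{lem:thick} applies with $\kappa=s$. After at most $s/2$ edges are deleted at each end, $f$ lifts to $p^+$, with ends within $50s$ of $a_j$ and $b_j$.

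Let $A$ be the period of $R_j$. Delete fewer than $|A|\leq3\tau\ell\leq s$ further edges, so that the label becomes $u^k$ for a cyclic permutation $u$ of $A^{\pm1}$. Then $1\leq k<n$, and the ends are within $60s$ of $a$ and $b$ in $p^+$. By Proposition~\ref{prop:structure}(4), we have $d(a,b)\geq10^4s$ and $n|u|=|R_j|\leq3\,d(a,b)$. This proves the claim.

\emph{Claim 2. Whichever path was chosen, $R_j$ lies within $O(s)$ of the image of $c_{ab}$.}

The loop $R_{ab}$ passes within $O(s)$ of $a$ and $b$, and hence of $a'$ and $b'$. Both arcs of $R_j$ between $a'$ and $b'$ are $2$-taut, by Lemma~\ref{lem:loop}. By Lemma~\ref{lem:convex}, both lie within $O(s)$ of $R_{ab}$. The claim follows.

Write $c_j$ for this cycle. Divide $q$ by vertices $z_0=q_-,\dots,z_k=q_+$ into pieces of lengths between $\mu$ and $2\mu$. For $0<i<k$ define $y_i\in Y$ as follows. If $z_i\in I_j$, let $y_i$ be a vertex of $c_j$ nearest to $z_i$ in $X$. If $z_i$ lies in no $I_j$, let $y_i$ be a vertex of $p$ nearest to $z_i$. By Claim 2 and Proposition~\ref{prop:structure}(1),(2),
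\[
d(z_i,y_i)=O(s)\leq\rho\mu/2 .
\]
If $q_-=1$, put $y_0=x$; otherwise discard the first piece of $q$. If $q_+=pt$, put $y_k=y$; otherwise discard the last piece.

We check that $d_Y(y_i,y_{i+1})\leq25\mu$. If both vertices were defined by means of the same $I_j$, then \eqref{eq:cycle} gives the bound $7\mu$.

Otherwise, we show that for $l=i,i+1$ there is a vertex $w_l$ of $p$ with
\[
d_Y(y_l,w_l)\leq7\mu,\qquad d(z_l,w_l)\leq3\mu .
\]
This is clear if $y_l$ lies on the path $pt$. Suppose that $y_l$ was defined by means of $I_j$. Then an end of $I_j$ lies on $q[z_i,z_{i+1}]$. By Proposition~\ref{prop:structure}(3), $z_l$ is within $2\mu+5\rho\ell+s$ of one of the two grid vertices to which $c_j$ is joined. Call this grid vertex $w_l$. The corresponding attaching vertex of $c_j$ is within $2.1\mu$ of $y_l$ in $X$. So \eqref{eq:cycle} gives $d_Y(y_l,w_l)\leq7\mu$.

Now $d(w_i,w_{i+1})\leq8\mu$. Since $p$ is geodesic, the same bound holds in $Y$. Hence $d_Y(y_i,y_{i+1})\leq22\mu$.

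We can therefore apply Lemma~\ref{lem:thick} with $\kappa=\mu$. Nothing is deleted at the start if $q_-=1$, and then the lift starts at $x$. Otherwise, at most $3\mu\leq\lfloor\ell/10\rfloor$ edges are deleted there in total. The other end is symmetric. This proves (C2).
\end{proof}

\begin{lem}\label{lem:size}
There are constants $C$ and $E$ such that, for every input of size $\ell$, the following hold.
\begin{enumerate}
\item The chart $\Gamma(p,t)$ has at most $C(1+\ell)^E$ vertices and edges.
\item For every $r\geq1$, its vertices can be covered by at most $C(1+\ell/r)^E$ sets of diameter at most $r$ in $\Gamma(p,t)$.
\end{enumerate}
\end{lem}
\begin{proof}
Step B makes $O(\sigma^{-2})$ choices, so $Y$ has $O(\sigma^{-2}\ell)$ edges. Hence there is $M\geq2$, depending only on $\sigma$, with the following property. For $\ell>\ell_0$, the chart $\Gamma(p,t)$ is a quotient of the union of a connected graph with at most $M\ell$ edges and at most $M$ charts, each computed from an input of size at most $\ell/2$. Note that $p^+$ is not part of this union, and that Step 2 of thickening only identifies vertices. So $M$ does not depend on the size of $p^+$, or on the separated sets used in Step 2.

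Expanding this description $O(1+\log\ell)$ times gives (1). For (2), expand it until every remaining input has size at most $\max\{r/10,\ell_0\}$. This takes $j=O(1+\log(1+\ell/r))$ levels. Each of the at most $M^j$ remaining charts has diameter at most $r$, or else has bounded size. Each of the at most $2M^j$ graphs $Y$ met on the way is covered by $O(M(1+\ell/r))$ sets of diameter at most $r$. Taking unions and quotients does not increase distances, and (2) follows.
\end{proof}

\subsection{Curve shortening}
Let $w$ be a word of length $L>\ell_0$. The procedure $\Geo$ writes $w$ as a product $w_1\cdots w_k$ of a bounded number of subwords, each of length at most $\rho L/4$. It computes geodesic words $p_i$ for $w_1\cdots w_i$ in turn, starting with the empty word $p_0$.
\begin{itemize}
\item If $|p_i|\leq L/4$, then $p_{i+1}$ is the result of applying $\Geo$ to $p_iw_{i+1}$. This word has length at most $L/2$.
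\item If $|p_i|>L/4$, then $|w_{i+1}|\leq\rho|p_i|$. Compute $\Gamma(p_i,w_{i+1})$, and let $p_{i+1}$ be the label of a shortest path between its marked vertices.
\end{itemize}
In the second case, every path from $x$ to $y$ has label equal to $p_iw_{i+1}$ in $B$. By (C2), every geodesic from $1$ to $p_iw_{i+1}$ lifts to such a path. So $p_{i+1}$ is a geodesic word for $w_1\cdots w_{i+1}$. Together with Proposition~\ref{prop:chart}, this completes the inductive proof that both procedures are correct.

\begin{thm}\label{thm:time}
The procedures $\Geo$ and $\Cha$ run in polynomial time.
\end{thm}
\begin{proof}
In both thickenings performed by $\Cha$, the number of edges of the graph being thickened is a bounded multiple of $\kappa$. So the set $N$ has bounded size, and Step 1 makes a bounded number of calls.

The attached charts have inputs of size at most $5\kappa$, and $\kappa/h$ is bounded. By Lemma~\ref{lem:size}(2), $Z$ is covered by a bounded number of sets of diameter at most $h$. Each of them contains at most one member of an $h$-separated set. So Step 2 also makes a bounded number of calls.

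The procedure $\Geo$ makes a bounded number of calls by construction. All other work, including Step B, takes polynomial time by Lemmas~\ref{lem:size}(1) and~\ref{lem:search}.

Let $T_C(L)$ and $T_G(L)$ be the maximal running times of $\Cha$ and $\Geo$ on inputs of size at most $L$. For some constant $K$ and all $L>\ell_0$, we have
\begin{align*}
T_C(L)&\leq K\bigl(T_C(L/2)+T_G(L/2)\bigr)+KL^K,\\
T_G(L)&\leq K\bigl(T_C(L)+T_G(L/2)\bigr)+KL^K.
\end{align*}
So $T=T_C+T_G$ satisfies $T(L)\leq K'T(L/2)+K'L^K$ for a constant $K'$. Hence $T$ is bounded by a polynomial.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:word} and~\ref{thm:interval}]
Given $w$, compute a geodesic word $p$ for $w$, and then the chart $\Gamma(p)$. By (C2), the labels of the shortest paths from $x$ to $y$ are exactly the geodesic words for $w$. The lexicographically least of them is found by breadth-first search.

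The union of all geodesics from $1$ to $w$ is the image in $X$ of the union of these shortest paths. It has polynomial size by Lemma~\ref{lem:size}. To compute it, we test all pairs of vertices for equality in $B$ using $\Geo$.
\end{proof}

\subsection{Conjugacy problem}
A word is \emph{cyclically geodesic} if all its cyclic permutations are geodesic.

\begin{lem}\label{lem:cyclic}
Given a word $u$, one can compute in polynomial time a cyclically geodesic word $U$ and a word $a$ with $U=a^{-1}ua$ in $B$.
\end{lem}
\begin{proof}
Apply $\Geo$ to every cyclic permutation of the current word. If one of them is shortened, continue with the shorter word, and record the prefix used to permute. This happens at most $|u|$ times.
\end{proof}

\begin{prop}\label{prop:conjugator}
Let $U$ and $V$ be nonempty cyclically geodesic words that are conjugate in $B$, with $|U|\geq|V|$. Then there are cyclic permutations $U',V'$ of $U,V$, a vertex of $\Gamma(U')$ with image $g$, and a prefix $V_1$ of $V'$, such that $z=gV_1^{-1}$ satisfies $U'=zV'z^{-1}$.
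\end{prop}
\begin{proof}
By Theorem~\ref{thm:Ol}(6), we have $U'=zV'z^{-1}$ for some $U'$, $V'$ and $z$ with $|z|<2\tau|U|\leq\rho|U|$. The path $q$ labelled by $V'$ and starting at $z$ is a geodesic. It ends at $zV'=U'z$, so its ends are within $\rho|U|$ of $1$ and $U'$. Its core is nonempty, and it lifts to $\Gamma(U')$ by (C2). Any vertex of the core has the form $g=zV_1$ for a prefix $V_1$ of $V'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conj}(1)]
By Lemma~\ref{lem:cyclic}, we may replace the input by cyclically geodesic words $U$ and $V$, with $|U|\geq|V|$. If one of them is empty, they are conjugate if and only if both are empty.

Otherwise, enumerate the cyclic permutations $U'$ and $V'$, the vertices of $\Gamma(U')$, and the prefixes of $V'$. This gives polynomially many words $z$, each of linear length by (C1). Test the equality $U'=zV'z^{-1}$ for each of them using $\Geo$. By Proposition~\ref{prop:conjugator}, the inputs are conjugate if and only if some test succeeds. In that case, $z$ and the recorded prefixes give a conjugating element for the original words.
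\end{proof}

\subsection{Centralizers and simultaneous conjugacy}

\begin{proof}[Proof of Theorem~\ref{thm:conj}(2) and (3)]
For (2), we may assume that the element is given by a nonempty cyclically geodesic word $U$. It is conjugate to $A^j$ for a period $A$, with $0<|j|\leq n/2$, and its centralizer is cyclic of order $n$. If $|j|\leq2$, then $U$ generates its centralizer, because $n$ is odd.

Suppose that $|j|\geq3$. By Theorem~\ref{thm:Ol}(6) and Lemma~\ref{lem:axis}, we have $U'=zWz^{-1}$ for cyclic permutations $U'$ of $U$ and $W$ of $A^j$, with $|z|\leq3\tau|U|$. The path labelled by $W$ and starting at $z$ is straight, and its ends are within $\rho|U|$ of $1$ and $U'$. Its core has length at least $0.7|W|\geq2|A|$, and lifts to $\Gamma(U')$. So this chart has two vertices whose images $g$ and $g'$ are one period apart on the path. Then $g'g^{-1}$ has order $n$ and commutes with $U'$.

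It is therefore enough to test the elements $U'$ and $g'g^{-1}$, for all cyclic permutations $U'$ of $U$ and all pairs of vertices of $\Gamma(U')$. We take one that has order $n$ and commutes with $U'$, and conjugate it back. There are polynomially many candidates, and each test consists of a bounded number of calls of $\Geo$.

For (3), let the tuples be $(u_i)$ and $(v_i)$. If all $u_i$ are trivial, we check whether all $v_i$ are trivial. Otherwise, choose $i$ with $u_i\neq1$. The elements conjugating $u_i$ to $v_i$ form the empty set or a coset of the centralizer of $u_i$. By (1) and (2), we can list its $n$ elements in polynomial time. We then test each of them on the whole tuple.
\end{proof}

\end{document}
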